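\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zk}{\mathrm Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ASL}{\mathrm{ASL}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title[$\SL_d(\Z)$-invariant random subsets]{The classification of $\SL_d(\Z)$-invariant random subsets of $\Z^d$ via bundles of nilsystems}
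\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the random subsets of $\Z^d$, and more generally the random fields, whose law is invariant under a finite-index subgroup of $\SL_d(\Z)$, $d\ge3$. Every ergodic one is obtained by drawing a polynomial map from $\Z^d$ to a product of nilmanifolds according to a homogeneous measure, and then sampling independently on the lines through the origin. This solves a problem of Fr\k{a}czyk and Machado. The statement fails for $d=2$. We also classify the invariant random fields of $\ASL_2(\Z)$, a case they left open, and of many other affine groups, including thin ones. The proofs rest on the measurable selection of nilsystems due to Jamneshan and Machado.
\end{abstract}

\maketitle

\section{Introduction}

De Finetti \cite{df} determined the random sequences whose law does not change when the indices are permuted. For general alphabets (see \cite{hs}) his theorem reads as follows.

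\begin{theorem}\label{t:df}
Let $D$ be a countably infinite set and $A$ a standard Borel space. A random field $(X_v)_{v\in D}$ with values in $A$ is invariant and ergodic under the finitary permutations of $D$ if and only if the $X_v$ are independent and identically distributed.
\end{theorem}

A smaller symmetry group allows more examples. The set $\{v\in\Z^d:Q(v)\in[0,\frac12]\}$, where $Q$ is a Haar random polynomial of given degree with coefficients in $\T=\R/\Z$, has a law invariant under $\ASL_d(\Z)=\SL_d(\Z)\ltimes\Z^d$. Prompted by a question of Marklof on point processes \cite{marklof}, Fr\k{a}czyk and Machado \cite{fm} took up the classification of $\ASL_d(\Z)$-invariant random subsets of $\Z^d$ for $d\geq3$. They left open the case $d=2$, where property (T) is not available \cite[\S1.1]{fm}. They also raised the problem of describing the random subsets that are invariant only under the linear group $\SL_d(\Z)$, suggesting that an approximation theorem might hold for $d\ge4$ \cite[\S1.2]{fm}.

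In this note we solve both problems. For the linear group we obtain an exact description, valid for all $d\ge3$. It uses \emph{homogeneous random polynomials}: random polynomial maps from $\Z^d$ to a countable product of nilmanifolds, whose finite-dimensional projections are Haar distributed on finite unions of subnilmanifolds of the space of polynomials. See Definition~\ref{d:hom}.

\begin{theorem}\label{t:main}
Let $d\ge3$, let $\Gamma\le\SL_d(\Z)$ have finite index, and let $A$ be a standard Borel space. An $A$-valued random field $(X_v)_{v\in\Z^d\setminus\{0\}}$ is $\Gamma$-invariant and ergodic if and only if it can be coupled with a $\Gamma$-homogeneous random polynomial $\bP:\Z^d\to\bM$ so that, for some Borel map $\kappa:\bM\to\Prob(A^{\Z\setminus\{0\}})$, conditionally on $\bP$:
\begin{itemize}
\item[(i)] the restrictions of $X$ to the different lines through the origin are independent;
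\item[(ii)] for every primitive vector $v$, the sequence $(X_{nv})_{n\ne0}$ has law $\kappa(\bP(v))$.
\end{itemize}
\end{theorem}

Random subsets are the case $A=\{0,1\}$. The origin is omitted because an ergodic field is constant there. The bound $d\ge3$ is sharp, see Example~\ref{e:farey}.

The difficulty in Theorem~\ref{t:main} is that translations do not act, so there is no $\Z^d$-system to which Host--Kra--Ziegler theory \cite{hk,z} could be applied. We create one by looking at the structured part of the field from a distant random point. This system is typically far from ergodic, since its ergodic components remember the leading coefficients of the polynomial we are looking for. Here we use the idea of Jamneshan and Machado \cite{jm}: nilsystem models of the ergodic components can be selected measurably from a countable list. Up to a small error, this places the whole system in one compact space of polynomials. We carry the polynomial back to the origin by extrapolating along random arithmetic progressions and taking a median, a device borrowed from the self-correction of polynomials \cite{blr,rs}. The selection does not respect the action of $\Gamma$. To restore invariance we pass to a compact convex set of joinings and apply the measure rigidity theorem of Benoist and Quint \cite{bq}.

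Nilsystems already appear in de Finetti type theorems for processes on $\Z$ invariant under translations and dilations \cite{fr} (see also \cite{jenvey}), and nilspaces appear in cubic exchangeability \cite{cs}. The work closest to ours is \cite{fm}. The reduction of the affine problem to Host--Kra factors, by unipotent averaging and the concatenation theorem of Tao and Ziegler \cite{tz}, is taken from that paper, and so is the use of bundles of nilsystems in that problem.

Our second result treats affine groups. Call a finitely generated group $\Gamma\le\SL_d(\Z)$ \emph{admissible} if its Zariski closure is Zariski connected and semisimple without compact factors.

\begin{theorem}\label{t:affine}
Let $\Gamma\le\SL_d(\Z)$ be an admissible group which acts irreducibly on $\Q^d$ and contains a unipotent element other than the identity. Put $\Delta=\Gamma\ltimes\Z^d$. A random field $(X_v)_{v\in\Z^d}$ with values in a standard Borel space $A$ is $\Delta$-invariant and ergodic if and only if it can be coupled with a $\Delta$-homogeneous random polynomial $\bP:\Z^d\to\bM$ so that, for some Borel map $\kappa:\bM\to\Prob(A)$, conditionally on $\bP$ the variables $X_v$ are independent with laws $\kappa(\bP(v))$.
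\end{theorem}

This covers $\ASL_d(\Z)$ for every $d\ge2$. It also covers $\mathrm{Sp}_{2g}(\Z)\ltimes\Z^{2g}$, and thin groups $\Gamma$ such as the one generated by $\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\3&1\end{smallmatrix}\right)$. For $\ASL_d(\Z)$ with $d\geq3$, \cite[Theorem 1.2]{fm} asserts approximation by sets sampled from torus-valued polynomials. Example~\ref{e:heis} shows that non-abelian nilmanifolds cannot be avoided, even approximately, so the class of models in that statement has to be enlarged. Our proofs do not use the results of \cite{fm}.

\section{Preliminaries}\label{s:prelim}

We fix notation and state the results that we import. Probability spaces are standard, functions are real-valued, and systems are not assumed to be ergodic. A transformation $g$ acts on functions by $gf=f\circ g^{-1}$. We write $[N]=\{1,\dots,N\}$.

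Let a finitely generated abelian group $U$ act on a probability space, preserving the measure, and let $H_1,\dots,H_s\le U$. The \emph{box seminorms} of a bounded function are defined by $\norm f_\emptyset=\int f$ and
\[
\norm f_{H_1,\dots,H_s}^{2^s}=\lim_{N\to\infty}\frac1{|F_N|}\sum_{h\in F_N}\norm{f\cdot hf}_{H_1,\dots,H_{s-1}}^{2^{s-1}},
\]
where $(F_N)$ is a F{\o}lner sequence in $H_s$. There is a $U$-invariant $\sigma$-algebra $\Zk(H_1,\dots,H_s)$, the \emph{box factor}, such that
\[
\norm f_{H_1,\dots,H_s}=0\quad\Longleftrightarrow\quad\E(f\mid\Zk(H_1,\dots,H_s))=0 .
\]
In this notation an element of $U$ stands for the group it generates. The $k$th Host--Kra factor of $H$ is $\Zk_k(H)=\Zk(H,\dots,H)$, with $k+1$ entries, and we put $\Zk_\infty(H)=\bigvee_k\Zk_k(H)$. We call a $U$-system \emph{structured} if $\Zk_\infty(U)$ is its full $\sigma$-algebra.

\begin{lemma}\label{l:box}
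The following hold.
\begin{itemize}
\item[(a)] If $f$ is measurable with respect to a factor, then $\E(f\mid\Zk(H_1,\dots,H_s))$ is the same whether computed in the system or in the factor. In particular, the conditional expectations onto any two box factors commute.
\item[(b)] $\Zk(H_1,\dots,H_s)$ contains the $H_i$-invariant sets for each $i$.
\item[(c)] If $H'\le H$, then $\Zk_\infty(H)\subseteq\Zk_\infty(H')$. If $H_1,\dots,H_s$ have finite index in $H$, then $\Zk(H_1,\dots,H_s)\subseteq\Zk_\infty(H)$. In particular $\Zk_\infty(u^q)=\Zk_\infty(u)$ for $q\neq0$.
\item[(d)] Conditional expectations onto $\Zk_k(U)$ can be computed on the ergodic components. An ergodic $k$-step nilsystem equals its own factor $\Zk_k$.
\end{itemize}
\end{lemma}

\begin{proof}
These facts are standard, see \cite{host}, \cite[\S2]{tz}, \cite[\S2]{dks} and \cite{hkb}. For the last assertion of (a), note that each of the two orthogonal projections preserves the range of the other.
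\end{proof}

Thus factors and countable disjoint unions of structured systems are structured. We need the concatenation theorem of Tao and Ziegler.

\begin{theorem}\label{t:tz}
For subgroups $H_1,\dots,H_s$ and $H'_1,\dots,H'_{s'}$ of $U$,
\[
\Zk(H_1,\dots,H_s)\cap\Zk(H_1',\dots,H'_{s'})\subseteq\Zk\bigl((H_i+H'_j)_{i\le s,\,j\le s'}\bigr).
\]
\end{theorem}

\begin{proof}
See \cite[Theorem 1.16]{tz}.
\end{proof}

The next lemma is a variant of the Bessel inequality in \cite{tz}.

\begin{lemma}\label{l:bessel}
Let $U\cong\Z^n$ be a subgroup of a group acting by measure-preserving transformations, let $w_1,\dots,w_s\in U$, and let $f$ be bounded with $\E(f\mid\Zk_\infty(U))=0$. Let $g_1,g_2,\dots$ normalize $U$ and fix $f$. Suppose that for all distinct $j_1,\dots,j_n$ and all $i_1,\dots,i_n$ the elements $g_{j_l}w_{i_l}g_{j_l}^{-1}$, $1\le l\le n$, generate a finite-index subgroup of $U$. Then $\E(f\mid\Zk(w_1,\dots,w_s))=0$.
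\end{lemma}

\begin{proof}
Let $\Pi_j$ be the conditional expectation onto $\Zk(g_jw_1g_j^{-1},\dots,g_jw_sg_j^{-1})$. These projections commute. By Theorem~\ref{t:tz} and Lemma~\ref{l:box}(c), a product of $n$ distinct ones is the projection onto a subspace of $L^2(\Zk_\infty(U))$, so it annihilates $f$. Decomposing $f$ into joint eigenvectors of $\Pi_1,\dots,\Pi_J$ gives
\[
\sum_{j\le J}\norm{\Pi_jf}_2^2\le(n-1)\norm f_2^2 .
\]
Since $g_jf=f$, every term equals $\norm{\E(f\mid\Zk(w_1,\dots,w_s))}_2^2$. Now let $J\to\infty$.
\end{proof}

We turn to polynomials. A \emph{filtered nilmanifold} is a quotient $M=G/\Lambda$ of a connected, simply connected nilpotent Lie group by a lattice, together with rational ideals $\mathfrak g=\mathfrak g_0=\mathfrak g_1\supseteq\mathfrak g_2\supseteq\cdots$ of its Lie algebra, eventually zero, such that $[\mathfrak g_i,\mathfrak g_j]\subseteq\mathfrak g_{i+j}$. The lower central series is one such filtration. Consider the maps
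\[
p:\Z^d\to G,\qquad p(v)=\exp\Bigl(\sum_ip_i(v)\Bigr),
\]
where $p_i$ is a homogeneous polynomial of degree $i$ with values in $\mathfrak g_i$. Under pointwise multiplication they form a connected, simply connected nilpotent Lie group $\Poly(G)$. Those with values in $\Lambda$ form a lattice $\Poly(\Lambda)$, see \cite[Chapter 14]{hkb}. We identify the compact nilmanifold
\[
\Poly(M)=\Poly(G)/\Poly(\Lambda)
\]
with the set of maps $v\mapsto p(v)\Lambda$, with the topology of pointwise convergence. The group $\ASL_d(\Z)$ acts on it by the automorphisms $P\mapsto P\circ\gamma^{-1}$. Note that $\Poly(M\times M')=\Poly(M)\times\Poly(M')$. A \emph{connected subnilmanifold} is a closed orbit of a closed connected subgroup.

\begin{definition}[Homogeneous random polynomial]\label{d:hom}
Let $\Delta\le\ASL_d(\Z)$, let $M_1,M_2,\dots$ be filtered nilmanifolds, and put $\bM=\prod_iM_i$. A \emph{random polynomial} $\bP:\Z^d\to\bM$ is a random element $(P_1,P_2,\dots)$ of $\prod_i\Poly(M_i)$. It is \emph{$\Delta$-homogeneous} if its law is $\Delta$-invariant and ergodic and, for every $n$, the law of $(P_1,\dots,P_n)$ is the average of the Haar measures of finitely many connected subnilmanifolds of $\Poly(M_1\times\dots\times M_n)$, which $\Delta$ permutes transitively.
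\end{definition}

\begin{remark}
If $d\geq2$ and $\Delta$ contains a Zariski dense subgroup of $\SL_d(\Z)$, these subnilmanifolds have a simple form. Each is an orbit of a subgroup whose Lie algebra is an $\SL_d(\R)$-submodule of $\bigoplus_i\mathfrak g_i\otimes V_i$, where $V_i$ is the space of real forms of degree $i$. The $V_i$ are absolutely irreducible and pairwise non-isomorphic. Hence that Lie algebra is $\bigoplus_i\mathfrak h_i\otimes V_i$, for subspaces $\mathfrak h_i\subseteq\mathfrak g_i$ with $[\mathfrak h_i,\mathfrak h_j]\subseteq\mathfrak h_{i+j}$.
\end{remark}

Our polynomials come from the following theorem of Jamneshan and Machado. A \emph{bundle of nilsystems} is a $\Z^d$-system $\bigsqcup_n\Xi_n\times N_n/\Lambda_n$. Here $(\Xi_n)$ is a countable measurable partition of a probability space, $N_n$ is a compactly generated nilpotent Lie group with lattice $\Lambda_n$, the fibers carry Haar measure, and $v\cdot(\xi,m)=(\xi,\alpha_\xi(v)m)$ with $\alpha_\xi\in\Hom(\Z^d,N_n)$ depending measurably on $\xi\in\Xi_n$.

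\begin{theorem}\label{t:jm}
For every $\Z^d$-system and every $k\ge1$, the factor $\Zk_k(\Z^d)$ is an inverse limit of bundles of nilsystems.
\end{theorem}

\begin{proof}
See \cite[Theorem 1.2]{jm}.
\end{proof}

In particular, structured $\Z$-systems have entropy zero. We use the theorem in the following form.

\begin{lemma}\label{l:select}
Let $(Y,\eta,S)$ be a $\Z^d$-system, let $f:Y\to[0,1]$ be $\Zk_\infty(\Z^d)$-measurable, and let $\varepsilon>0$. There are a filtered nilmanifold $M$, a continuous $\Phi:M\to[0,1]$ and a measurable map $y\mapsto P_y\in\Poly(M)$ such that
\[
\int|f(S^vy)-\Phi(P_y(v))|\,d\eta(y)\le\varepsilon\qquad\text{for all }v\in\Z^d.
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{t:jm}, $f$ can be approximated in $L^1$ by a function on a bundle factor. After refining the partition of the base, we find that $f$ is within $\varepsilon$ of a finite sum $F(\xi,m)=\sum_{n\le n_0}1_{\Xi_n}(\xi)F_n(m)$ with continuous $F_n:N_n/\Lambda_n\to[0,1]$.

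By \cite[\S1.11]{l1}, $N_n/\Lambda_n$ embeds in a nilmanifold $M_n$ of a connected, simply connected group, in such a way that every translation of $N_n/\Lambda_n$ extends to a translation of $M_n$. Filter $M_n$ by the lower central series and extend $F_n$ to a continuous function $M_n\to[0,1]$. Each orbit $v\mapsto\alpha_\xi(v)m$ has the form $a_1^{v_1}\cdots a_d^{v_d}m$, so it lies in $\Poly(M_n)$. Put
\[
M=\prod_{n\le n_0}(M_n\times\T),\qquad
\Phi\bigl((m_n,z_n)_n\bigr)=\min\Bigl(1,\sum_nF_n(m_n)\sin^2(\pi z_n)\Bigr).
\]
Suppose that $y$ lies over $(\xi,m)$. Let the $n$th component of $P_y$ be $v\mapsto(\alpha_\xi(v)m,\frac12)$ if $\xi\in\Xi_n$, and a fixed constant with $z_n=0$ otherwise. Then $\Phi(P_y(v))=F(v\cdot(\xi,m))$, and the lemma follows from the invariance of $\eta$.
\end{proof}

Next we describe the invariant measures on $\Poly(M)$. The first part of the following theorem is due to Leibman, the second to Benoist and Quint.

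\begin{theorem}\label{t:rigid}
Let $M=G/\Lambda$ be a filtered nilmanifold.
\begin{itemize}
\item[(a)] Let $p:\Z^r\to G$ be a map such that $\log p$ is polynomial. There is a finite-index subgroup of $\Z^r$ such that, on each of its cosets, $p(n)\Lambda$ equidistributes along every F{\o}lner sequence in a connected subnilmanifold of $M$.
\item[(b)] Let $\Gamma$ be admissible and let $\theta$ be the uniform measure on a finite symmetric generating set. Every probability measure $\rho$ on $\Poly(M)$ with $\theta*\rho=\rho$ is $\Gamma$-invariant. If it is ergodic, it is an average of the Haar measures of finitely many connected subnilmanifolds.
\end{itemize}
\end{theorem}

\begin{proof}
For (a), see \cite{l2}. Part (b) is \cite[Theorem 1.1]{bq} for the Lie group $\Gamma\ltimes\Poly(G)$ and its lattice $\Gamma\ltimes\Poly(\Lambda)$. That theorem requires the Zariski closure of $\Gamma$ in the adjoint representation to be Zariski connected and semisimple without compact factors. This holds because $\Gamma$ acts on the Lie algebra of $\Poly(G)$ through an algebraic representation of $\SL_d$.
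\end{proof}

\begin{lemma}\label{l:hom}
Let $\Gamma$ be admissible and let $\Delta$ be $\Gamma$ or $\Gamma\ltimes\Z^d$. Every $\Delta$-invariant and ergodic random polynomial is $\Delta$-homogeneous.
\end{lemma}

\begin{proof}
Let $\rho$ be a $\Delta$-ergodic invariant measure on some $\Poly(M)$. It suffices to show that $\rho$ is a finite convex combination of Haar measures of connected subnilmanifolds. Indeed, distinct such measures are mutually singular, so $\Delta$ permutes them, and it does so transitively by ergodicity. For $\Delta=\Gamma$ we are done by Theorem~\ref{t:rigid}(b).

Let $\Delta=\Gamma\ltimes\Z^d$ and let $\rho_0$ be a $\Gamma$-ergodic component of $\rho$. Each of the finitely many Haar measures that make up $\rho_0$ is the limit distribution of an orbit $(a^nP)_{n\in\Z}$ with $a\in\Poly(G)$. Apply Theorem~\ref{t:rigid}(a), in the nilmanifold $\Poly(M)$, to the maps $(t,n)\mapsto(a^nP)(\,\cdot+t)$. It shows that the averages of the translates of $\rho_0$ converge, along every F{\o}lner sequence of $\Z^d$, to one and the same finite combination $\bar\rho_0$ of Haar measures. The measure $\bar\rho_0$ is $\Z^d$-invariant. It is also $\Gamma$-invariant, because $\Gamma$ fixes $\rho_0$ and permutes the F{\o}lner sequences. Since $\rho$ is the mean of the measures $\bar\rho_0$, ergodicity gives $\rho=\bar\rho_0$ for almost every $\rho_0$.
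\end{proof}

Finally, Theorem~\ref{t:affine} requires the following estimate.

\begin{theorem}\label{t:pet}
Let $p_1,\dots,p_m:\Z\to\Z^d$ be nonconstant polynomials with nonconstant pairwise differences. There are nonzero $w_1,\dots,w_s\in\Z^d$ such that, for every $\Z^d$-system $(Y,\eta,T)$ and all bounded $f_1,\dots,f_m$ with $\norm{f_1}_{w_1,\dots,w_s}=0$,
\[
\frac1N\sum_{n\le N}\prod_{i=1}^mT^{p_i(n)}f_i\longrightarrow0\quad\text{in }L^2(\eta).
\]
\end{theorem}

\begin{proof}
See \cite[Theorem 2.5]{dfks}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

We first dispose of the ``if'' direction. Under (i) and (ii), the joint law of $(\bP,X)$ is $\Gamma$-invariant. Let $\phi$ be an invariant $L^2$ function of $(\bP,X)$, and put $\phi_0=\phi-\E(\phi\mid\bP)$. Approximate $\phi_0$ by a function $\phi_1$ with $\E(\phi_1\mid\bP)=0$ which depends on $\bP$ and on finitely many lines. All $\Gamma$-orbits of lines are infinite, so by Neumann's lemma some $\gamma\in\Gamma$ moves this finite set off itself. Then $\langle\phi_1,\gamma\phi_1\rangle=0$ by (i), while $\langle\phi_0,\gamma\phi_0\rangle=\norm{\phi_0}_2^2$. Hence $\phi_0=0$, and $\phi$ is constant because $\bP$ is ergodic.

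For the ``only if'' direction we may assume that $\Gamma=\SL_d(\Z)$. Indeed, the average $\bar\mu$ of the finitely many $\SL_d(\Z)$-translates of a $\Gamma$-ergodic law $\mu$ is $\SL_d(\Z)$-ergodic. Suppose that it is represented by $(\bP,\kappa)$. The law of $\bP$ has finitely many $\Gamma$-ergodic components, and they are $\Gamma$-homogeneous by Lemma~\ref{l:hom}. By the previous paragraph they decompose $\bar\mu$ into finitely many $\Gamma$-ergodic laws. One of these must be $\mu$.

The rest of this section uses the following notation.
\begin{itemize}
\item $d\ge3$ and $\Gamma=\SL_d(\Z)$. The field $X$ is realized on $A^{\Z^d\setminus\{0\}}$ with an ergodic invariant law $\mu$, and $\gamma X_v=X_{\gamma v}$.
\item $D$ is the set of primitive vectors and $B=A^{\Z\setminus\{0\}}$. For $v\in D$ we put $X_{[v]}=(X_{nv})_{n\ne0}\in B$.
\item $\mathcal I_v$ is the space of functions in $L^\infty(\mu)$ fixed by the stabilizer of $v$. It contains the bounded functions of $X_{[v]}$. For $f\in\mathcal I_v$, the function $\gamma f$ depends only on $\gamma v$.
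\item For $w\in\Z^d$ and an integral linear form $\ell$ with $\ell(w)=0$, the \emph{transvection} $u_{w,\ell}\in\Gamma$ is $z\mapsto z+\ell(z)w$. We have
\[
u_{w,\ell}u_{w',\ell}=u_{w+w',\ell},\qquad u_{w,\ell}u_{w,\ell'}=u_{w,\ell+\ell'},\qquad gu_{w,\ell}g^{-1}=u_{gw,\ell\circ g^{-1}}.
\]
\end{itemize}

\subsection*{The structured part of the field}

\begin{lemma}\label{l:sharp}
Let $v\in D$ and $f\in\mathcal I_v$. The function
\[
f^\sharp:=\E(f\mid\Zk_\infty(u))
\]
is the same for all transvections $u$ with $uv\ne v$.
\end{lemma}

\begin{proof}
First let $u=u_{w,\ell}$ and $u'=u_{w,\ell'}$ both move $v$. By Lemma~\ref{l:box}(c) we may pass to powers and assume that $\ell(v)=\ell'(v)$. Then $u^nv=u'^nv$, and so $u^nf=u'^nf$, for all $n\in\Z$. Thus $u$ and $u'$ act in the same way on the $\sigma$-algebra generated by these functions. By Lemma~\ref{l:box}(a) they give the same conditional expectation. We denote it by $f_w$. It is defined for all $w\in\Z^d\setminus\Q v$.

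Now let $v,w,w'$ be linearly independent. Choose integral forms with
\[
\ell(w)=\ell(w')=0\ne\ell(v),\qquad\ell'(v)=\ell'(w')=0\ne\ell'(w),
\]
and put $U=\{u_{z,\ell}:z\in\Z w+\Z w'\}\cong\Z^2$. The element $g=u_{w',\ell'}$ fixes $v$, $w'$ and $\ell$, and $g^jw=w+j\ell'(w)w'$. Hence $g$ normalizes $U$ and fixes $f_0=f-\E(f\mid\Zk_\infty(U))$, and any two of the conjugates $g^ju_{w,\ell}g^{-j}$ generate a finite-index subgroup of $U$. Lemma~\ref{l:bessel} gives $\E(f_0\mid\Zk_k(u_{w,\ell}))=0$ for all $k$. Since $\Zk_\infty(U)\subseteq\Zk_\infty(u_{w,\ell})$, we obtain $f_w=\E(f\mid\Zk_\infty(U))$. By symmetry, $f_w=f_{w'}$.

For arbitrary $w,w'\notin\Q v$, the assumption $d\ge3$ provides a vector $w''$ outside the two planes $\Q v+\Q w$ and $\Q v+\Q w'$. Then $f_w=f_{w''}=f_{w'}$.
\end{proof}

Conjugates of transvections are transvections. Hence $(\gamma f)^\sharp=\gamma f^\sharp$, where $\gamma f$ is regarded as an element of $\mathcal I_{\gamma v}$. In particular $f\mapsto f^\sharp$ is a projection of $\mathcal I_v$ into itself. Moreover, $f^\sharp$ is $\Zk_\infty(u)$-measurable for \emph{every} transvection $u$, since it is $u$-invariant when $uv=v$.

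\begin{lemma}\label{l:indep}
Let $v_0,\dots,v_m\in D$ lie on distinct lines through the origin, and let $f_i\in\mathcal I_{v_i}$. Then $\int\prod_if_i\,d\mu=\int\prod_if_i^\sharp\,d\mu$.
\end{lemma}

\begin{proof}
We may assume that $m\ge1$. Replacing the functions one at a time, it suffices to show that the left-hand side vanishes when $f_0^\sharp=0$. As $d\ge3$, there is $w\in\Z^d$ outside all the planes $\Q v_0+\Q v_i$. For $1\le i\le m$ choose integral forms with
\[
\ell_i(w)=\ell_i(v_i)=0,\qquad\ell_i(v_0)=c,
\]
where $c\ne0$ does not depend on $i$. The transvections $u_i=u_{w,\ell_i}$ commute, and
\[
u_1^{n_1}\cdots u_m^{n_m}v_0=u_1^{n_1+\dots+n_m}v_0 .
\]
Therefore $\norm{f_0}_{u_1,\dots,u_m}=\norm{f_0}_{u_1,\dots,u_1}=0$. On the other hand $u_if_i=f_i$, so $f_1\cdots f_m$ is $\Zk(u_1,\dots,u_m)$-measurable by Lemma~\ref{l:box}(b). It is thus orthogonal to $f_0$.
\end{proof}

For $v\in D$ let $K_v\in\Prob(B)$ be the conditional law of $X_{[v]}$ given $\Zk_\infty(u)$, where $u$ is any transvection moving $v$. Then $\gamma K_v=K_{\gamma v}$, and $K_{-v}$ is the image of $K_v$ under the reversal $n\mapsto-n$. Lemma~\ref{l:indep} says that
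\begin{equation}\label{e:product}
\mathrm{law}\bigl(X_{[v_0]},\dots,X_{[v_m]}\bigr)=\E\bigl(K_{v_0}\otimes\dots\otimes K_{v_m}\bigr)
\end{equation}
for vectors on distinct lines. It remains to identify the law of the field $(K_v)_{v\in D}$.

Fix a Borel function $h:B\to[0,1]$. Put
\[
Y_v=\int h\,dK_v=h(X_{[v]})^\sharp\quad(v\in D),\qquad Y_v=0\quad(v\in\Z^d\setminus D).
\]
Then $Y$ is a $\Gamma$-invariant random element of $[0,1]^{\Z^d}$. We write $(S^ty)_v=y_{v+t}$ for the shift on this space.

\subsection*{The view from a distant point}

\begin{lemma}\label{l:far}
Let $t$ be uniform in $[N]^d$ and independent of $Y$, and let $\eta$ be a weak limit of the laws of $S^tY$ along a sequence $N\to\infty$. Then $([0,1]^{\Z^d},\eta,S)$ is a structured $\Z^d$-system.
\end{lemma}

\begin{proof}
The measure $\eta$ is clearly shift-invariant. Let $\lambda$ be the law of $(y_{ne_1})_{n\in\Z}$ under $\eta$, and let $\sigma$ be the shift on $[0,1]^\Z$. We first show that $(\lambda,\sigma)$ is structured.

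For $q\ge1$ let $\lambda_q$ be the law of $(Y_{ne_1+qe_2})_{n\in\Z}$. The transvection $u:z\mapsto z+z_2e_1$ shifts this sequence by $q$, and all of its terms are $\Zk_\infty(u)$-measurable. Hence $(\lambda_q,\sigma^q)$ is structured. Put $\bar\lambda_q=\frac1q\sum_{r=1}^q\sigma^r\lambda_q$. Then $(\bar\lambda_q,\sigma^q)$ is a factor of a disjoint union of $q$ structured systems. By Lemma~\ref{l:box}(c), $(\bar\lambda_q,\sigma)$ is structured.

Write $t=(t_1,t')$, and let $q$ be the greatest common divisor of the entries of $t'$. Some element of $\Gamma$ fixes $e_1$ and sends $(0,t')$ to $qe_2$. So for this value of $t$ the sequence $(Y_{t+ne_1})_n$ has law $\sigma^{t_1}\lambda_q$. Since $d-1\ge2$, the distribution of $q$ converges as $N\to\infty$ to the probability distribution $q^{1-d}/\zeta(d-1)$. Therefore
\[
\lambda=\frac1{\zeta(d-1)}\sum_{q\ge1}q^{1-d}\,\bar\lambda_q .
\]
Thus $(\lambda,\sigma)$ is a factor of a countable disjoint union of structured systems, and it is structured.

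The same holds in every coordinate direction. Let $\Pi_{i,k}$ be the conditional expectation onto $\Zk_k(S^{e_i})$ in $L^2(\eta)$. By Lemma~\ref{l:box}(a),
\[
\norm{y_0-\Pi_{1,k}\cdots\Pi_{d,k}\,y_0}_2\le\sum_{i=1}^d\norm{y_0-\Pi_{i,k}\,y_0}_2\longrightarrow0\qquad(k\to\infty).
\]
The projections commute, so Theorem~\ref{t:tz} shows that $\Pi_{1,k}\cdots\Pi_{d,k}\,y_0$ is $\Zk_\infty(\Z^d)$-measurable. Hence so is $y_0$, and its translates generate the system.
\end{proof}

\subsection*{Returning to the origin}

Call a pair $(v,t)$ \emph{unimodular} if it extends to a basis of $\Z^d$.

\begin{lemma}\label{l:correct}
For every $\varepsilon>0$ there are $J\in\N$ and a Lipschitz function $\Psi:[0,1]^J\to[0,1]$ such that, for all unimodular pairs $(v,t)$,
\[
\E\bigl|Y_v-\Psi(Y_{v+t},\dots,Y_{v+Jt})\bigr|\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Since $d\ge3$, the group $\Gamma$ is transitive on unimodular pairs. So $(Y_{v+nt})_n$ always has the law $\lambda_1$ of the previous proof. This process is structured, hence of entropy zero. Consequently every finite-valued function of $Y_v$, and therefore $Y_v$ itself, is measurable with respect to $(Y_{v+nt})_{n\ge1}$. Lipschitz functions of finitely many of these variables are dense in $L^1$, and they may be truncated to $[0,1]$.
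\end{proof}

The point of the next lemma is that a single nilmanifold serves all $v$ at once.

\begin{lemma}\label{l:approx}
For every $\varepsilon>0$ there are a filtered nilmanifold $M$, a continuous $\Phi:M\to[0,1]$ and a coupling of $Y$ with a random $P\in\Poly(M)$ such that
\[
\E|Y_v-\Phi(P(v))|\le\varepsilon\qquad\text{for all }v\in D.
\]
\end{lemma}

\begin{proof}
Let $\delta>0$, and take $J$ and $\Psi$ from Lemma~\ref{l:correct} with error $\delta^2$. Let $t$ be uniform in $[N]^d$ and independent of $Y$. For $v\in D$ let $\chi_v$ be the indicator of the event that $(v,t)$ is unimodular, that is, that $t$ is primitive in $\Z^d/\Z v\cong\Z^{d-1}$. For each fixed $v$, the usual sieve gives
\[
\lim_{N\to\infty}\E\chi_v=\frac1{\zeta(d-1)}\ge\frac6{\pi^2}>0.6 .
\]
Along a subsequence, $(Y,S^tY,S^{2t}Y,\dots,S^{Jt}Y,(\chi_v)_v)$ converges in law to a tuple which we denote by $(Y,Y^1,\dots,Y^J,(\chi_v)_v)$. In the limit, for every $v\in D$, the variable $\chi_v$ is independent of $Y$, has mean greater than $0.6$, and satisfies
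\begin{equation}\label{e:limit}
\E\bigl(\chi_v\,|Y_v-\Psi(Y^1_v,\dots,Y^J_v)|\bigr)\le\delta^2 .
\end{equation}

The law of $jt$ is at most $j^d$ times the uniform law on $[jN]^d$. So the law of $Y^j$ is at most $j^d\eta_j$ for some measure $\eta_j$ as in Lemma~\ref{l:far}. Apply Lemma~\ref{l:select} to $\eta_j$ and the function $y\mapsto y_0$. We obtain a random polynomial $P^j$, which is a measurable function of $Y^j$, and a continuous $\Phi_j$ such that $\sup_v\E|Y^j_v-\Phi_j(P^j(v))|$ is as small as we wish. Put $P'=(P^1,\dots,P^J)$ and $\Phi'=\Psi(\Phi_1,\dots,\Phi_J)$. As $\Psi$ is Lipschitz, by \eqref{e:limit} we can arrange that
\[
\E\bigl(\chi_v\,|Y_v-\Phi'(P'(v))|\bigr)\le2\delta^2\qquad(v\in D).
\]
Since $\chi_v$ is independent of $Y$,
\[
\beta_v:=\PP\bigl(|Y_v-\Phi'(P'(v))|>\delta\bigm|Y\bigr)\le0.4+\delta^{-1}\E\bigl(\chi_v\,|Y_v-\Phi'(P'(v))|\bigm|Y\bigr).
\]
By Markov's inequality, $\beta_v\le0.45$ outside an event of probability at most $40\delta$.

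Let $L$ be odd, and let $P'_1,\dots,P'_L$ be conditionally independent copies of $P'$ given $Y$. Put $P=(P'_1,\dots,P'_L)$, and let $\Phi(m_1,\dots,m_L)$ be the median of $\Phi'(m_1),\dots,\Phi'(m_L)$. This is a continuous function. If $|Y_v-\Phi(P(v))|>\delta$, then more than half of the copies err by more than $\delta$ at $v$. When $\beta_v\le0.45$, Chebyshev's inequality bounds the conditional probability of this by $100/L$. Hence
\[
\E|Y_v-\Phi(P(v))|\le41\delta+100/L
\]
for all $v\in D$. Choose $\delta$ small and $L$ large.
\end{proof}

\subsection*{Restoring the invariance}

The couplings just constructed have no reason to be invariant. The following lemma repairs this. We state it in a form that also applies in Section~\ref{s:affine}.

\begin{lemma}\label{l:model}
Let $\Gamma$ be any admissible group, let $\Delta$ be $\Gamma$ or $\Gamma\ltimes\Z^d$, and let $D\subseteq\Z^d$ be $\Delta$-invariant. Let $(K_v)_{v\in D}$ be a $\Delta$-invariant and ergodic field with values in $\Prob(B)$, where $B$ is a standard Borel space. Suppose that for every Borel $h:B\to[0,1]$ the field $Y_v=\int h\,dK_v$ satisfies the conclusion of Lemma~\ref{l:approx}. Then there are a $\Delta$-homogeneous random polynomial $\bP:\Z^d\to\bM$ and a Borel map $\kappa:\bM\to\Prob(B)$ such that $(K_v)_{v\in D}$ and $(\kappa(\bP(v)))_{v\in D}$ have the same law.
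\end{lemma}

\begin{proof}
Integration against a countable separating family of functions $h_r:B\to[0,1]$ identifies $\Prob(B)$ with a Borel subset of $C=[0,1]^\N$. For $r,n\in\N$ let $M_{r,n}$ and $\Phi_{r,n}$ be given by the hypothesis for $h_r$ and $\varepsilon=2^{-n}$, and put $\bM=\prod_{r,n}M_{r,n}$. Let $\mathcal J$ be the set of probability measures $\tau$ on the compact space
\[
C^D\times\prod_{r,n}\Poly(M_{r,n})
\]
whose first marginal is the law of $K$ and which satisfy
\begin{equation}\label{e:joining}
\int\bigl|k_v(r)-\Phi_{r,n}(P_{r,n}(v))\bigr|\,d\tau(k,\bP)\le2^{-n}\qquad(v\in D,\ r,n\in\N).
\end{equation}
This set is convex, weakly compact and $\Delta$-invariant. It is nonempty, because the given couplings can be realized conditionally independently over $K$. If $\Delta=\Gamma\ltimes\Z^d$, replace $\mathcal J$ by its subset of $\Z^d$-invariant elements. That subset is nonempty because $\Z^d$ is amenable, and $\Gamma$-invariant because $\Z^d$ is normal in $\Delta$.

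With $\theta$ as in Theorem~\ref{t:rigid}(b), the continuous affine map $\tau\mapsto\theta*\tau$ has a fixed point $\tau\in\mathcal J$. Let $\rho$ be its second marginal. By Theorem~\ref{t:rigid}(b), the projection of $\rho$ to each finite subproduct is $\Gamma$-invariant. Hence $\rho$ is $\Delta$-invariant.

Define $\kappa:\bM\to C$ by $\kappa(m)(r)=\limsup_n\Phi_{r,n}(m_{r,n})$, and redefine it to be a fixed element of $\Prob(B)$ wherever its value lies outside $\Prob(B)$. By \eqref{e:joining} we have $k_v=\kappa(\bP(v))$ for all $v\in D$, $\tau$-almost surely. So the equivariant map $\bP\mapsto(\kappa(\bP(v)))_{v\in D}$ sends $\rho$ to the law of $K$. That law is ergodic, so it is also the image of almost every ergodic component of $\rho$. Such a component is $\Delta$-homogeneous by Lemma~\ref{l:hom}.
\end{proof}

\noindent\emph{Conclusion of Theorem \ref{t:main}.}
The field $(K_v)_{v\in D}$ is a factor of $X$, so it is ergodic. By Lemmas~\ref{l:approx} and \ref{l:model} it has the law of $(\kappa(\bP(v)))_{v\in D}$ for a $\Gamma$-homogeneous $\bP$. In particular $\kappa(\bP(-v))$ is almost surely the reversal of $\kappa(\bP(v))$, so (i) and (ii) consistently define a random field. By \eqref{e:product} this field has law $\mu$. \qed

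\section{Proof of Theorem \ref{t:affine}}\label{s:affine}

The ``if'' direction is proved as before, with points in place of lines. For the converse, let $X$ have a $\Delta$-invariant ergodic law $\mu$, and write $T$ for the action of $\Z^d$, so that $T^vX_0=X_v$.

We use the following avoidance property. Given finitely many nonzero vectors and finitely many proper subspaces of $\Q^d$, some $g\in\Gamma$ moves all the vectors outside all the subspaces. Indeed, by irreducibility each condition $gw\in W$ defines a proper closed subset of the Zariski closure of $\Gamma$, and this closure is an irreducible variety.

\begin{lemma}\label{l:affine}
Let $f_0,\dots,f_m\in L^\infty(\mu)$ be $\Gamma$-invariant and let $v_0,\dots,v_m\in\Z^d$ be distinct. Then
\[
\int\prod_iT^{v_i}f_i\,d\mu=\int\prod_iT^{v_i}\E(f_i\mid\Zk_\infty(\Z^d))\,d\mu .
\]
\end{lemma}

\begin{proof}
The group $\Gamma$ preserves $\Zk_\infty(\Z^d)$, so the conditional expectations are again $\Gamma$-invariant. It therefore suffices to show that the left-hand side vanishes when $m\ge1$, $v_0=0$ and $\E(f_1\mid\Zk_\infty(\Z^d))=0$.

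By the avoidance property, the given unipotent element has a conjugate $u\in\Gamma$ which fixes none of the vectors $v_i-v_j$, $i\ne j$. Then the maps $p_i(n)=u^nv_i$, $1\le i\le m$, are polynomials as in Theorem~\ref{t:pet}, and by invariance
\begin{equation}\label{e:unip}
\int f_0\prod_{i=1}^mT^{v_i}f_i\,d\mu=\int f_0\prod_{i=1}^mT^{p_i(n)}f_i\,d\mu\qquad(n\in\Z).
\end{equation}
Let $w_1,\dots,w_s$ be the vectors supplied by that theorem. Choose $g_1,g_2,\dots\in\Gamma$ inductively so that no $g_jw_i$ lies in the span of $d-1$ or fewer of the vectors $g_{j'}w_{i'}$ with $j'<j$. These elements satisfy the hypothesis of Lemma~\ref{l:bessel} for $U=\Z^d$. Hence $\norm{f_1}_{w_1,\dots,w_s}=0$. Averaging \eqref{e:unip} over $n$ finishes the proof.
\end{proof}

Let $K_v\in\Prob(A)$ be the conditional law of $X_v$ given $\Zk_\infty(\Z^d)$. The field $K$ is a $\Delta$-equivariant factor of $X$. Functions of $X_0$ are $\Gamma$-invariant, so Lemma~\ref{l:affine} shows that $(X_{v_0},\dots,X_{v_m})$ has law $\E(K_{v_0}\otimes\dots\otimes K_{v_m})$ for distinct $v_0,\dots,v_m$. Lemma~\ref{l:select}, applied to the functions $\int h\,dK_0$, verifies the hypothesis of Lemma~\ref{l:model} with $D=\Z^d$ and $B=A$. Thus $K$ has the law of $(\kappa(\bP(v)))_v$ for a $\Delta$-homogeneous $\bP$, which proves Theorem~\ref{t:affine}. \qed

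\subsection*{Sharpness}

Both examples below use the following observation. Let $R$ be a random set sampled from an invariant random polynomial as in Theorem~\ref{t:main} or \ref{t:affine}, and let $\pi_v=\PP(v\in R\mid\bP)$. Let $u$ be a transvection or a translation in the acting group such that the points $u^nv$ lie on distinct lines, respectively are distinct. Then
\begin{equation}\label{e:obs}
\E\bigl(1_R(v)\mid\Zk_\infty(u)\bigr)=\pi_v .
\end{equation}
Indeed, $u$ acts on each $\Poly(M)$ by a unipotent automorphism. So the ergodic components of this action are nilsystems of bounded step, and $\bP$ is $\Zk_\infty(u)$-measurable by Lemma~\ref{l:box}(d). On the other hand, all Host--Kra seminorms of $1_R(v)-\pi_v$ vanish, by conditional independence.

\begin{example}[Theorem~\ref{t:main} fails for $d=2$]\label{e:farey}
The vertices of the Farey graph are the primitive vectors of $\Z^2$ up to sign, and two are adjacent if they form a basis. Its triangles are glued along a trivalent tree. Give one triangle a uniformly random proper coloring from a palette of four colors. Proceeding along the tree, give each new vertex one of the two available colors, uniformly and independently. The coloring of every finite subtree of triangles is then uniform among its proper colorings, so the law is $\SL_2(\Z)$-invariant. Let $R$ be the set of primitive vectors of the first color.

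Let $u(x,y)=(x+y,y)$. The neighbors $v_n=(n,1)$ of $e_1$ form a path. Given the color of $e_1$, which is $u$-invariant, their colors form a mixing Markov chain on the other three colors. Hence
\[
\E\bigl(1_R(v_n)\mid\Zk_\infty(u)\bigr)=\tfrac13\bigl(1-1_R(e_1)\bigr).
\]
Suppose that almost every ergodic component of $R$ had the form described in Theorem~\ref{t:main}. Then \eqref{e:obs}, conditional independence and Lemma~\ref{l:box}(d) would give $\PP(v_0,v_1\in R)=\frac19\cdot\frac34$. But this probability is $0$, since $v_0$ and $v_1$ are adjacent.
\end{example}

\begin{example}[Tori do not suffice]\label{e:heis}
Let $d\ge2$, and let $M=G/\Lambda$ be the Heisenberg nilmanifold with its lower central series. The Haar measure of $\Poly(M)$ is $\ASL_d(\Z)$-invariant. Under this measure, the image of $P(ne_1)$ in the horizontal torus $\T^2$ is almost surely an affine function of $n$ whose slope $(\alpha,\beta)$ has $1,\alpha,\beta$ rationally independent. Let $P$ be distributed according to an ergodic component with the same property. Let $z\in G$ be central and act on $M$ as a free involution. Choose a Borel set $W\subseteq M$ with $zW=M\setminus W$, and put
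\[
R=P^{-1}(W),\qquad\psi=2\cdot1_W-1 .
\]

Let $Q:\Z^d\to\T^m$ be any translation-invariant random polynomial of bounded degree. Let $R'$ be obtained by keeping each $v$ independently with probability $\phi(Q(v))$, for a Borel function $\phi$. We claim that $R\triangle R'$ has intensity $\frac12$ in every translation-invariant coupling.

Extend the coupling, by relative products, to a translation-invariant coupling that includes $P$ and $Q$. The law of $(P(0),Q(0))$ is a mixture of the limit distributions of the sequences $(P(ne_1),Q(ne_1))$. By Theorem~\ref{t:rigid}(a), it is therefore a mixture of Haar measures on orbits of connected subgroups $H\le G\times\R^m$, and each orbit maps onto $\T^2$. Then $H$ maps onto the abelianization of $G$, so $[H,H]$ is the center of $G$. Thus the law of $(P(0),Q(0))$ is invariant under $z$. It follows that
\[
\PP(0\in R)=\tfrac12,\qquad\E\bigl(\psi(P(0))\,\phi(Q(0))\bigr)=0 .
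\]
Apply \eqref{e:obs} to $R'$ and the translation by $e_1$. Since $\psi(P(0))$ is measurable with respect to the factor $\Zk_\infty$ of this translation, we get $\E(\psi(P(0))1_{R'}(0))=0$. Hence
\[
\PP(0\in R\triangle R')=\PP(0\in R)-\E\bigl(\psi(P(0))1_{R'}(0)\bigr)=\tfrac12 .
\]
\end{example}

\end{document}
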